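\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\tr}{tr}
\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\newcommand{\aleg}[2]{\genfrac{[}{]}{}{}{#1}{#2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Four-ranks of real quadratic fields ordered by regulator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $r\geq 0$ a positive proportion of real quadratic fields, ordered by regulator, have a class group of $4$-rank $r$. The same holds in the real and imaginary families $\QQ(\sqrt{dn(n+1)})$, for each square-free $d\neq-1$. In particular, the Hilbert $2$-class field is multiquadratic for a positive proportion of these fields.
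\end{abstract}
\maketitle

\section{Introduction}

In \cite{CL} Cohen and Lenstra proposed a random model for the odd part of the class group $\Cl(K)$ of a quadratic field $K$. Gerth \cite{Ger84}, \cite{Ger87} extended it to the prime $2$. The $2$-torsion of $\Cl(K)$ is given by genus theory, so the first invariant that behaves randomly is the $4$-rank
\[
\rk_4\Cl(K)=\dim_{\FF_2}2\Cl(K)/4\Cl(K).
\]
For fields ordered by discriminant, its distribution was determined by Fouvry and Kl\"uners. Put $\eta_r=\prod_{1\leq j\leq r}(1-2^{-j})$.

\begin{theorem}[\cite{FK07}]\label{thm:FK}
Let $r\geq0$. The proportion of imaginary $(w=0)$, respectively real $(w=1)$, quadratic fields with $4$-rank $r$, ordered by discriminant, is
\begin{equation}\label{eq:gerth}
2^{-r(r+w)}\frac{\eta_\infty}{\eta_r\,\eta_{r+w}}.
\end{equation}
\end{theorem}

Smith \cite{Smi} went on to treat the whole $2$-part of the class group of imaginary quadratic fields. The family of discriminants relevant to the negative Pell equation, which is thin by a power of a logarithm, is treated by Fouvry and Kl\"uners \cite{FK10} and by Koymans and Pagano \cite{KP}.

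Real quadratic fields have a second classical ordering, by the fundamental unit $\epsilon_K>1$, or equivalently by the regulator. Sarnak \cite{Sar} found the average class number of real quadratic orders when they are ordered by their units, and Raulf \cite{Rau} treated fundamental discriminants. Let
\[
\mathcal F(X)=\{K\text{ real quadratic}:\epsilon_K\leq X\}.
\]
These fields have the form $\QQ(\sqrt{t^2\pm4})$ with $t\leq X+1$. There are about $2X$ of them, and their discriminants go up to about $X^2$. A law of the shape \eqref{eq:gerth} in this ordering would imply a positive answer to the following question.

\begin{problem}\label{problem}
Does every $r\geq0$ occur as the $4$-rank of a positive proportion of the fields in $\mathcal F(X)$?
\end{problem}

To our knowledge, this was not known for any value of $r$. The proofs in \cite{FK07}, \cite{FK10}, \cite{KP}, \cite{Smi} vary some factors of the discriminant while the others are held fixed, and this cannot be done within the values of a polynomial. A sieve controls the prime factors up to a small power of $X$. The remaining prime factors change the $4$-rank by a bounded amount. Discarding them is therefore acceptable for upper bounds, as in the work of Koymans, Pagano and Sofos \cite{KPS} on Selmer groups and class groups, but it loses the exact value of the $4$-rank.

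In this paper we answer Problem \ref{problem}.

\begin{theorem}\label{thm1}
For every $r\geq0$ we have
\[
\liminf_{X\to\infty}\frac{\#\{K\in\mathcal F(X):\rk_4\Cl(K)=r\}}{\#\mathcal F(X)}>0 .
\]
\end{theorem}

We deduce this from a result on polynomial families, which also covers imaginary fields.

\begin{theorem}\label{thm2}
Let $d\neq-1$ be a square-free integer and let $r\geq0$. The set of positive integers $n$ with
\[
\rk_4\Cl\big(\QQ(\sqrt{dn(n+1)})\big)=r
\]
has positive lower density. The same holds for the narrow class group.
\end{theorem}

Taking $t=c(2n+1)$ gives the same statement for $\QQ(\sqrt{d(t^2-c^2)})$, for any fixed $c\geq1$. When $r=0$ the $2$-part of the class group is elementary abelian, so the Hilbert $2$-class field lies in the genus field.

\begin{corollary}\label{cor}
For a positive proportion of real quadratic fields ordered by regulator, the Hilbert $2$-class field is a multiquadratic extension of $\QQ$.
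\end{corollary}

Our results are lower bounds. We do not prove that the densities exist, and the constants that we obtain are very small. See Section \ref{sec:density}.

We briefly describe the proof. If each of $n$ and $n+1$ is a small number times a prime, then reciprocity expresses the $4$-rank through the small primes alone. Counting such $n$ with given small factors is a problem of twin prime type, which we avoid. We take many linear forms such that every pair of them yields two consecutive integers, and we regard the forms as the vertices of a graph. Being a small number times a prime is a property of a vertex. The Legendre symbols between small prime factors of two different forms belong to a single edge. We show that these symbols can steer the $4$-rank to any value, and that they make the graph so random that every large set of vertices spans an edge of $4$-rank $r$. It then does not matter which vertices have a large prime factor.

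Systems of linear forms of this kind are due to Heath-Brown \cite{HB}, and Hildebrand \cite{Hil} used them to obtain sets of consecutive integers of positive density. The use of four-cycles comes from the theory of quasi-random graphs \cite{CGW}. We model the small primes as in Kubilius \cite{Kub}. The treatment of Legendre symbols as random matrix entries goes back to Gerth \cite{Ger84}; see also \cite{SD}, \cite{Smi}.

\section{Preliminaries and notation}

The letters $p,q$ denote primes. We write $\leg{a}{b}$ for the Jacobi symbol, $\aleg{a}{p}\in\FF_2$ for the additive Legendre symbol, and $(a,b)_v\in\FF_2$ for the additive Hilbert symbol at a place $v$. All matrices have entries in $\FF_2$ unless stated otherwise. For a matrix $M$, not necessarily square, we put $\cork M=\dim\ker M^T$.

The integers $d$ and $r$ of Theorem \ref{thm2} are fixed throughout. Implied constants may depend on $r$. Any other dependence is indicated by a subscript.

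We use R\'edei's description \cite{Red} of the $4$-rank of the narrow class group $\Cl^+(K)$.

\begin{lemma}\label{lem:redei}
Let $K=\QQ(\sqrt D)$ be a quadratic field. Let $\mathcal N\subset\QQ^\times/\QQ^{\times2}$ be the group of those products of $-1$ and ramified primes that are norms from $K$. Then
\[
\dim\mathcal N=\rk_4\Cl^+(K)+\begin{cases}1&\text{if }D<0,\\2&\text{if }D>0.\end{cases}
\]
If $D<0$, or if some prime $q\equiv3\bmod4$ ramifies in $K$, then $\rk_4\Cl(K)=\rk_4\Cl^+(K)$.
\end{lemma}

\begin{proof}
By genus theory, the ramified prime ideals generate $\Cl^+(K)[2]$ with exactly one relation. A product of them of norm $x$ is a square in $\Cl^+(K)$ if and only if $x$ is the norm of an element. So the positive elements of $\mathcal N$ form a space of dimension $\rk_4\Cl^+(K)+1$. If $D<0$, all norms are positive. If $D>0$, then $-D$ is a negative element of $\mathcal N$.

For $D>0$ the kernel of $\Cl^+(K)\to\Cl(K)$ is generated by the class of $(\sqrt D)$, which has order at most $2$. If $q\equiv3\bmod4$ ramifies, then $(D,D)_q\neq0$. So this class is not a square, and it generates a direct summand.
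\end{proof}

\section{Parametrization}

\subsection{Consecutive integers from linear forms}

We need the following version of the construction in \cite{HB}.

\begin{lemma}\label{lem:HB}
For every $k$ there are positive integers $a_1<\dots<a_k$ with $8d(a_j-a_i)\mid a_i$ for all $i<j$.
\end{lemma}

\begin{proof}
The case $k=1$ is trivial. If $a_1,\dots,a_k$ have this property and $A=8|d|a_1\cdots a_k$, then so do $A,A+a_1,\dots,A+a_k$.
\end{proof}

Fix $k\geq11$ and such integers, and put
\[
L=8|d|\,k!\,(a_1\cdots a_k)^2,\qquad \ell_i=\ell_i(t)=1+\frac{L}{a_i}t\qquad(t\geq1).
\]
The number $L/a_i$ is divisible by $8$ and by every prime factor of $L$. Hence $\ell_i$ is a square unit in $\ZZ_q$ for each $q\mid L$. Since $a_j\ell_j-a_i\ell_i=a_j-a_i$ divides $L$, the numbers $\ell_1,\dots,\ell_k$ are pairwise coprime.

For $i<j$ let $u=a_i/(a_j-a_i)$ and $n=n_{ij}(t)=u\ell_i$. Then
\begin{equation}\label{eq:n}
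n=u\ell_i,\qquad n+1=(u+1)\ell_j,\qquad 8d\mid n .
\end{equation}
We write
\[
D=dn(n+1)=D_0\ell_i\ell_j,\qquad D_0=du(u+1).
\]
Let $S$ be the set of primes $q$ for which $\QQ_q(\sqrt{D_0})/\QQ_q$ is ramified. These are exactly the prime factors of $L$ that ramify in $\QQ(\sqrt D)$.

\subsection{A matrix on the small primes}

Let $z$ be a parameter. Let $B_i=B_i(t)$ be the set of primes $p\leq z$ that divide $\ell_i$ exactly once, and put
\[
\delta_p=\aleg{\ell_i/p}{p}\qquad(p\in B_i).
\]
For $i<j$ let $T=S\cup B_i\cup B_j$ and
\[
E=\begin{cases}\{-1\}&\text{if }d=1,\\ \{-1,\,n+1\}&\text{if }d>1,\\ \{n+1\}&\text{if }d<0.\end{cases}
\]
We define a matrix $M=M_{ij}(t)$, with rows indexed by $T\cup\{*\}$ and columns indexed by the disjoint union of $T$ and $E$, by
\[
M(q,x)=(x,D)_q\quad(q\in T),\qquad M(*,x)=\sum_{q\mid n+1}(x,D)_q .
\]
The next lemma shows that, for fixed $i$ and $j$, the matrix depends only on the sets $B_i,B_j$ and the symbols $\delta_p$.

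\begin{lemma}\label{lem:entries}
Let $x\in T\cup\{-1\}$.
\begin{enumerate}
\item[(i)] For $q\in S$ we have $M(q,x)=(x,D_0)_q$ and $M(q,n+1)=(u+1,D_0)_q$.
\item[(ii)] For $q\in B_i\cup B_j$ and $x\neq q$ we have $M(q,x)=\aleg{x}{q}$.
\item[(iii)] For $q\in B_i$ we have $M(q,q)=\delta_q+\aleg{-du}{q}$ and $M(q,n+1)=0$.
\item[(iv)] For $q\in B_j$ we have $M(q,q)=\delta_q+\aleg{d(u+1)}{q}$ and $M(q,n+1)=\aleg{d}{q}$.
\item[(v)] If $x\in B_j$, or if $x\in S$ divides $u+1$, then $M(*,x)=\aleg{-d}{x}$. All other entries of the row $*$ are zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\ell_i$ and $\ell_j$ are squares in $\QQ_q$. For $q\in B_i\cup B_j$ we have $v_q(D)=1$. This gives (ii) and $(q,D)_q=\aleg{-D/q}{q}$. Parts (iii) and (iv) now follow from \eqref{eq:n} and the identity $(n+1,n(n+1))_q=0$.

For (v), note that $n+1$ is positive and is a square in $\QQ_q$ for all $q\mid 2dn$. By Hilbert reciprocity,
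\[
\sum_{q\mid n+1}(n+1,c)_q=0
\]
for every integer $c$ composed of primes dividing $2D$. Taking $c=D$ gives $M(*,n+1)=0$. Taking $c=x$ gives
\[
M(*,x)=\sum_{q\mid n+1}(x,dn)_q=\sum_{q\mid n+1}v_q(x)\aleg{-d}{q}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:corank}
Suppose that $\ell_i=P\prod_{p\in B_i}p$ and $\ell_j=P'\prod_{p\in B_j}p$ with primes $P,P'>z$. Then
\[
\rk_4\Cl^+\big(\QQ(\sqrt D)\big)=\cork M .
\]
\end{lemma}

\begin{proof}
The ramified primes are those in $T\cup\{P,P'\}$. The column labels are independent in $\QQ^\times/\QQ^{\times2}$. Their span $W$ lies in the group generated by $-1$ and the ramified primes.

Let $x\in W$. The symbol $(x,D)_v$ vanishes at the unramified primes and at infinity. So $Mx=0$ says that it also vanishes at the primes in $T$ and at $P'$. It then vanishes at $P$ by reciprocity. By the Hasse norm theorem, $\ker M=W\cap\mathcal N$.

Now $-D\in\mathcal N$, and $-D$ has odd valuation at $P$. If $d=1$, then also $n+1=(n+1)^2-D\in\mathcal N$. Hence $W\cap\mathcal N$ has codimension $1$ in $\mathcal N$ if $d\neq1$, and codimension $2$ if $d=1$. Since $\cork M=\dim\ker M-|E|+1$, the claim follows from Lemma \ref{lem:redei} in all three cases.
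\end{proof}

\section{Setting up a counting function}

We choose a large integer $m$ in terms of $r$, then a large integer $k$ in terms of $m$, and finally let $N\to\infty$. All estimates are asserted for $N$ sufficiently large in terms of $m$ and $L$. Put
\begin{equation}\label{eq:par}
\varepsilon=2^{-m/6},\qquad g=m^3,\qquad \theta=2^{-16g^2},\qquad z=N^{\varepsilon},\qquad y=z^{\exp(-2g)}.
\end{equation}
We call a prime \emph{low} if $p\leq y$ and \emph{high} if $y<p\leq z$. Let $H_i$ be the set of high primes in $B_i$. We write $\EE_t$ and $\PP_t$ for the average and the proportion over $1\leq t\leq N$.

Let $\alpha_i(t)=1$ if $\ell_i(t)=bP$ with $b\leq z$ and a prime $P>z$, and let $\alpha_i(t)=0$ otherwise. For $i<j$ let $F_{ij}(t)$ be the indicator function of $\cork M_{ij}(t)=r$, and put $F_{ji}=F_{ij}$. We want a lower bound for
\begin{equation}\label{eq:C}
\mathcal C(N)=\EE_t\sum_{i\neq j}\alpha_i\alpha_jF_{ij}.
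\end{equation}

Let $\mathcal Y_{ij}$ be the space of matrices $Y$ of the same shape as $M_{ij}$ that vanish outside $(H_i\times H_j)\cup(H_j\times H_i)$ and satisfy $Y(p,q)=Y(q,p)$ there. We put
\[
G_{ij}=G_{ji}=\frac{\#\{Y\in\mathcal Y_{ij}:\cork(M_{ij}+Y)=r\}}{\#\mathcal Y_{ij}},\qquad \Delta_{ij}=F_{ij}-G_{ij},\qquad\Delta_{ii}=0 .
\]
Thus $G_{ij}$ is the average of $F_{ij}$ over all formal values of the Legendre symbols between $H_i$ and $H_j$. The lower bound for $\mathcal C(N)$ rests on three estimates.

\begin{proposition}\label{prop}
If $m$ is sufficiently large in terms of $r$, the following hold.
\begin{enumerate}
\item[(i)] For every $i$ we have $\EE_t\,\alpha_i\geq\varepsilon+o(1)$.
\item[(ii)] For $i\neq j$ we have $\PP_t(G_{ij}<\theta)\ll\varepsilon^3$.
\item[(iii)] For distinct $i_1,i_2,i_3,i_4$ we have
\[
\EE_t\,\Delta_{i_1i_2}\Delta_{i_2i_3}\Delta_{i_3i_4}\Delta_{i_4i_1}\ll e^{-1/(10\varepsilon)}.
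\]
\end{enumerate}
\end{proposition}

It is essential that the implied constants do not depend on $m$, $k$ or $L$. We prove the proposition in Section \ref{sec:eval}.

\section{Analytic lemmas}

We start from a bound of Friedlander and Iwaniec for bilinear forms in the Jacobi symbol.

\begin{lemma}[{\cite[Lemma 2]{FI}}]\label{lem:bilinear}
Let $\beta_a,\beta'_b$ be complex numbers of modulus at most $1$, supported on odd integers. For $U,V\geq2$ we have
\[
\sum_{a\leq U}\sum_{b\leq V}\beta_a\beta'_b\leg{a}{b}\ll UV\big(U^{-1/6}+V^{-1/6}\big)(\log UV)^{7/6}.
\]
\end{lemma}

For linear sums we need only the following well-known one-sided bound, which is not affected by exceptional zeros.

\begin{lemma}\label{lem:onesided}
Let $\chi$ be a real non-principal character modulo $Q$, and let $Q\leq U\leq V$. Then
\[
\sum_{U<p\leq V}\frac{\chi(p)}{p}\leq O(1).
\]
\end{lemma}

\begin{proof}
By Mertens' estimates, $\sum_{p\leq X}\chi(p)/p=\log L(1+1/\log X,\chi)+O(1)$. The sum is therefore
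\[
\int_{1+1/\log V}^{1+1/\log U}-\frac{L'}{L}(\sigma,\chi)\,d\sigma+O(1).
\]
The integrand is bounded above by $O(\log Q)$, because the zeros contribute with the favourable sign to the partial fraction expansion; see \cite[Ch.~14]{Dav}.
\end{proof}

For an integer $x\neq0$ and an odd prime $p$, let $f_x(p)=-1$ if $\leg{x}{p}=-1$, and let $f_x(p)=1$ otherwise. Put
\[
\mathcal E(x)=\exp\Big(\sum_{p\leq y,\ p\nmid L}\frac{f_x(p)}{p}\Big).
\]

\begin{lemma}\label{lem:euler}
Let $c\neq0$ be composed of primes dividing $L$, and let $a$ be coprime to $L$. If $X$ is sufficiently large in terms of $c$ and $L$, then, uniformly in $y$,
\[
\sum_{\substack{X<x\leq2X\\x\equiv a\bmod L}}\mu^2(x)\,\mathcal E(cx)\ll\frac XL .
\]
\end{lemma}

\begin{proof}
We split the primes in the definition of $\mathcal E(cx)$ into four ranges. Since $cx$ is not a square, Lemma \ref{lem:onesided} shows that the primes $p>X^2$ contribute at most $O(1)$ to the exponent. In particular $\mathcal E(cx)\ll\log X$.

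Next consider $(\log X)^{30}<p\leq X^2$. The primes dividing $x$ contribute $O(1)$. Lemma \ref{lem:bilinear}, applied to dyadic ranges of $p$, gives
\[
\sum_{\substack{X<x\leq2X\\x\text{ odd}}}\Bigg|\sum_{\substack{(\log X)^{30}<p\leq\min(y,X^2)\\p\nmid L}}\frac1p\leg{cx}{p}\Bigg|\ll\frac{X}{(\log X)^3}.
\]
The $x$ for which the inner sum exceeds $1$ thus contribute $\ll X(\log X)^{-2}\leq X/L$ to the sum in the lemma, and we discard them.

The primes with $(\log X)^{1/2}<p\leq(\log X)^{30}$ contribute $O(1)$ to the exponent by Mertens' theorem. The product of the remaining primes is $X^{o(1)}$ and is coprime to $L$. For each of them, the mean of $\exp(f_{cx}(p)/p)$ over $x\bmod p$ is $1+O(p^{-2})$. We drop the factor $\mu^2(x)$ and conclude by the Chinese remainder theorem.
\end{proof}

\section{Prescribing the corank}

We now show that the symbols between $H_i$ and $H_j$ usually suffice to give the corank any value.

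Let $A$ be a matrix with rows indexed by $R\sqcup I_1\sqcup I_2$ and columns indexed by $C\sqcup I_1\sqcup I_2$, where $|C|-|R|\in\{0,1\}$. Put $I=I_1\cup I_2$. For $J\subset I$ let $A_J$ be the submatrix with rows $R\cup J$ and columns $C\cup J$. Let $\mathcal Y$ be the space of symmetric matrices supported on $(I_1\times I_2)\cup(I_2\times I_1)$.

\begin{lemma}\label{lem:LA}
Let $m$ be sufficiently large in terms of $r$, and let $g=m^3$. Assume that
\begin{enumerate}
\item[(A)] $\dim\ker A_\emptyset\leq m$;
\item[(B)] no non-zero vector in $\ker A$ or in $\ker A^T$ vanishes on $I$;
\item[(C)] $g\leq|I_1|,|I_2|\leq4g$.
\end{enumerate}
Let $\Sigma$ be a uniformly random symmetric matrix supported on $I\times I$, and let $M=A+\Sigma$. Then, with probability $1-O(2^{-m})$, there is a $Y\in\mathcal Y$ with $\cork(M+Y)=r$.
\end{lemma}

\begin{proof}
By (A) we also have $\dim\ker A_\emptyset^T\leq m$. We shall use that $\Sigma x$ is uniformly distributed in $\FF_2^I$ whenever $x$ does not vanish on $I$, and likewise for the submatrices of $\Sigma$ on $J\times J$.

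Let $J\subset I$. At most $2^{m+|J|}$ vectors are annihilated by the rows of $M_J$ indexed by $R$. At most $2^m$ of them vanish on $J$, and each of the others lies in $\ker M_J$ with probability $2^{-|J|}$. So $\EE\,|\ker M_J|\leq2^{m+1}$, and
\begin{equation}\label{eq:tail}
\PP(\dim\ker M_J>s)\leq2^{m+1-s}.
\end{equation}

\emph{Step 1: regular matrices.} Let $\mathcal X$ be the space of $x$ such that $Mx$ is supported on $I_1$. On $\mathcal X$ consider the quadratic form
\[
\phi(x)=x_{I_1}\cdot(Mx)_{I_1}
\]
and its polarization $\beta(x,x')=\phi(x+x')+\phi(x)+\phi(x')$. Let $\mathcal X'\subset\mathcal X$ be the orthogonal complement of $\ker M$ with respect to $\beta$. It consists of the $x\in\mathcal X$ for which $(Mx)_{I_1}$ is orthogonal to $\ker M$ in the usual sense. We call $M$ \emph{regular} if
\begin{enumerate}
\item[(R1)] no non-zero vector in $\ker M$ or in $\ker M^T$ vanishes on $I_2$;
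\item[(R2)] $\phi$ does not vanish identically on $\mathcal X'$.
\end{enumerate}
We claim that
\begin{equation}\label{eq:regular}
\PP(M\text{ is not regular})\ll2^{m-g/4}.
\end{equation}

By (B), a vector violating (R1) does not vanish on $I_1$. There are at most $2^{m+|I_1|}$ candidates for each of the two kernels, and each lies in the kernel with probability $2^{-|I|}$. So (R1) fails with probability at most $2^{m+1-g}$.

For (R2) we may assume, by \eqref{eq:tail}, that $\ker M$ and $\ker M_{I_2}$ have dimension at most $g/4$. Suppose that $\phi$ vanishes on $\mathcal X'$. Then $\mathcal X'$ is totally isotropic for $\beta$ and has codimension at most $g/4$ in $\mathcal X$. So the radical $\mathcal R$ of $\beta$ has codimension at most $g/2$. We have $\dim\mathcal X\geq g$, and the projection $\mathcal X\to\FF_2^{I_1}$ has kernel $\ker M_{I_2}$. Hence the image of $\mathcal R$ in $\FF_2^{I_1}$ has dimension at least $g/4$. Moreover $\phi$ vanishes on $\mathcal R\subset\mathcal X'$.

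Now $\mathcal X$, $\beta$ and $\mathcal R$ do not depend on the diagonal entries $\Sigma_{aa}$ with $a\in I_1$. These entries contribute the uniformly random linear form $\sum_{a\in I_1}\Sigma_{aa}x_a$ to $\phi$. So the event just described has probability at most $2^{-g/4}$. This proves \eqref{eq:regular}.

\emph{Step 2: lowering the corank by one.} Let $M$ be regular with $\cork M\geq1$, and let $\kappa=\dim\ker M\geq1$. Let $U\subset\FF_2^{I_1}$ be the space of vectors orthogonal to both $\ker M$ and $\ker M^T$. Every $w\in U$ has the form $Mx$ with $x\in\mathcal X'$, and $\psi(w)=w\cdot x$ does not depend on the choice of $x$. By (R2), $\psi$ is a non-zero quadratic form on $U$.

The space $U$ has codimension at most $2\kappa$, so it has a basis of vectors with at most $2\kappa+1$ non-zero entries. The form $\psi$ is non-zero on a basis vector or on a sum of two. We thus find $w\in U$ with $\psi(w)=1$ and at most $4\kappa+2$ non-zero entries. By (R1) there is a $v\in\FF_2^{I_2}$, with at most two non-zero entries, that is orthogonal neither to $\ker M$ nor to $\ker M^T$. Put
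\[
Y=wv^T+vw^T\in\mathcal Y .
\]
Suppose that $(M+Y)x=0$. Pairing with a vector of $\ker M^T$ that is not orthogonal to $v$ gives $w\cdot x=0$. Hence $Mx=(v\cdot x)w$. If $v\cdot x=1$, then $w\cdot x=\psi(w)=1$, a contradiction. So $x\in\ker M\cap v^\perp$. Conversely, this intersection lies in $\ker(M+Y)$. Therefore $\cork(M+Y)=\cork M-1$, and $Y$ has $O(\kappa)$ non-zero entries.

\emph{Step 3: raising the corank.} Let $h=2m+3(r+1)$. Fix subsets $I_1'\subset I_1$ and $I_2'\subset I_2$ of size $h$, identify both with $\{1,\dots,h\}$, and let $J=I\setminus(I_1'\cup I_2')$. By \eqref{eq:tail}, we have $\dim\ker M_J\leq2m$ with probability $1-O(2^{-m})$. Assume this.

Consider the vectors $x$ such that $Mx$ vanishes on $R\cup J$ and $x_{I_1'}=x_{I_2'}$. They form a space of dimension at least $h$. On it, the map $x\mapsto\bar x:=x_{I_1'}\in\FF_2^h$ has kernel $\ker M_J$. So this map is injective on some subspace $V$ of dimension $3(r+1)$. On $V$ consider the bilinear form
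\[
\gamma(x,x')=\bar x'\cdot(Mx)_{I_1'}+\bar x\cdot(Mx')_{I_2'} .
\]
There is a subspace $W\subset V$ of dimension $r+1$ on which $\gamma$ vanishes. Indeed, suppose that we have such a subspace $W_0$ of dimension $s\leq r$. The $x\in V$ with $\gamma(x,W_0)=\gamma(W_0,x)=0$ form a space in which $W_0$ has codimension at least $3(r+1-s)\geq3$. On a complement of $W_0$ in this space, the quadratic form $\gamma(x,x)$ has a non-trivial zero by Chevalley's theorem. We adjoin this zero to $W_0$.

We now ask for an $h\times h$ matrix $Z$ with
\[
Z\bar x=(Mx)_{I_1'},\qquad Z^T\bar x=(Mx)_{I_2'}\qquad\text{for all }x\in W .
\]
These equations prescribe the bilinear form with matrix $Z$ on $\FF_2^h\times\overline W$ and on $\overline W\times\FF_2^h$. The two prescriptions agree on $\overline W\times\overline W$ because $\gamma$ vanishes on $W$, so $Z$ exists. Let $Y_0\in\mathcal Y$ have the block $Z$ on $I_1'\times I_2'$, the block $Z^T$ on $I_2'\times I_1'$, and zeros elsewhere. Then $W\subset\ker(M+Y_0)$ and $(M+Y_0)_J=M_J$. Hence
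\[
\cork(M+Y_0)\geq r,\qquad\dim\ker(M+Y_0)\leq2m+2h .
\]

\emph{Step 4: conclusion.} Starting from $M+Y_0$, we apply Step 2 until the corank equals $r$. Each matrix that we meet has the form $M+Y$, where $Y\in\mathcal Y$ has $O(m^2)$ non-zero entries. So it suffices that all matrices of this form are regular. There are $g^{O(m^2)}$ such $Y$, and for each fixed $Y$ the matrix $M+Y$ has the same distribution as $M$. By \eqref{eq:regular}, the probability of failure is at most $g^{O(m^2)}2^{m-g/4}$. This is $O(2^{-m})$, since $g=m^3$.
\end{proof}

\section{Evaluating the counting function}\label{sec:eval}

\subsection{A model for the small primes}

Fix a set $\mathcal V$ of four indices. A \emph{configuration} assigns to each prime $p\leq z$ with $p\nmid L$ either no label or a label $(i,\delta)\in\mathcal V\times\FF_2$. An integer $t$ defines a configuration, in which each $p\in B_i(t)$ has the label $(i,\delta_p)$. By Lemma \ref{lem:entries}, every configuration determines the matrices $M_{ij}$, and hence $F_{ij}$ and $G_{ij}$, for $i,j\in\mathcal V$.

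In \emph{Model I} the primes are labelled independently, and $p$ receives each of the eight labels with probability
\[
\pi_p=\frac{p-1}{2p^2}.
\]
This is exactly the proportion of $t\bmod p^2$ that give that label.

\begin{lemma}\label{lem:modelI}
The configuration of a random $t\leq N$ is within $O(e^{-1/(10\varepsilon)})$ of Model I in total variation.
\end{lemma}

\begin{proof}
Let $b$ be the product of the labelled primes. In Model I we have
\[
\EE\,b^{1/\log z}=\prod_p\big(1+8\pi_p(p^{1/\log z}-1)\big)\ll1 .
\]
So $b>N^{1/10}$ has probability $\ll e^{-1/(10\varepsilon)}$.

Fix a configuration with $b\leq N^{1/10}$. The labels restrict $t$ to a union of classes modulo $b^2$. For each other prime $p\leq z$ with $p\nmid L$, we must sift out a proportion $8\pi_p\leq4/p$ of the classes modulo $p^2$. All these primes exceed $11$, so this is a sieve of dimension $4$ with absolute constants. The remainder for a square-free $s$ is at most $(bs)^2$.

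We apply the fundamental lemma \cite[Fundamental Lemma 6.3]{IK} at level $N^{1/10}$. The remainders add up to $O(N^{1/2})$, while the main term exceeds $N^{3/4}$. So the proportion of $t$ with this configuration is $1+O(e^{-1/(10\varepsilon)})$ times its probability in Model I. The lemma follows.
\end{proof}

Given a configuration, let $b_0$ be the product of the labelled low primes, and let $p_1<\dots<p_s$ be the labelled high primes. The \emph{type} of $p_a$ consists of its label, its class modulo $L$, and the symbols $\aleg{q}{p_a}$ for $q\mid b_0$. Let $\Xi$ consist of the configuration on the low primes and the list of the types of $p_1,\dots,p_s$. Let
\[
\sigma=\left(\aleg{p_a}{p_c}\right)_{a<c}.
\]
By Lemma \ref{lem:entries} and quadratic reciprocity, the matrices $M_{ij}$ are functions of $(\Xi,\sigma)$, once the high primes are replaced by their indices. Changing $\sigma_{ac}$ changes the entries in positions $(p_a,p_c)$ and $(p_c,p_a)$ of any matrix that contains both primes, and no other entries.

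In \emph{Model II}, $\Xi$ is distributed as in Model I, and $\sigma$ is uniformly random given $\Xi$.

\begin{lemma}\label{lem:modelII}
The pair $(\Xi,\sigma)$ attached to a random $t\leq N$ is within $O(e^{-1/(10\varepsilon)})$ of Model II in total variation.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:modelI} it suffices to compare the two models. We have $\EE s\ll g$. So we may assume, at a cost $e^{-1/\varepsilon}$, that $s$ is bounded in terms of $m$. At a cost $o(1)$ we may assume that $b_0$ has at most $(\log\log N)^2$ prime factors.

Condition on the low configuration. There are then $N^{o(1)}$ possible lists of types. By Fourier inversion in $\sigma$, it suffices to show the following. For each list of types and each non-trivial character of $\sigma$, the expectation of the character times the indicator function of the list is $O_m(y^{-1/25})$.

The probability that the labelled high primes are exactly $p_1,\dots,p_s$, with given labels, is $c_0\prod_a\omega(p_a)$. Here $c_0\leq1$ is a constant and $\omega(p)=\pi_p/(1-8\pi_p)\leq1/p$. Choose $a<c$ such that the character involves $\sigma_{ac}$. Fix the other primes, which have total weight $O_m(1)$. We are left with a sum
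\[
\sum_{y<p<p'\leq z}\frac{\beta_p\beta'_{p'}}{pp'}\leg{p}{p'},\qquad|\beta_p|,|\beta'_{p'}|\leq1 .
\]
Cover $(y,z]$ by $O(y^{1/20}\log z)$ disjoint intervals of the form $(U,U(1+y^{-1/20})]$. Pairs of primes in the same interval contribute $\ll y^{-1/20}\log z$ in total. By Lemma \ref{lem:bilinear}, each pair of distinct intervals contributes $\ll y^{-1/6}(\log z)^{7/6}$. Since $y$ is a fixed power of $N$, the sum is $O(y^{-1/25})$.
\end{proof}

\subsection{The low primes}

Fix $i<j$ in $\mathcal V$. Let $M^0$ be obtained from $M=M_{ij}$ by deleting the rows and columns of the high primes. In Model I we have $\EE\log b_0\ll\log y$, so
\begin{equation}\label{eq:b0}
\PP(b_0>y^\lambda)\ll1/\lambda\qquad(\lambda\geq1).
\end{equation}

We write a vector indexed by the columns of $M^0$ as a formal product $x_0x_1(n+1)^\nu$. Here $x_0$ is a square-free product of $-1$ and primes in $S$, the factor $x_1$ is a square-free product of low primes, and $\nu\in\{0,1\}$, with $\nu=0$ if $d=1$. By Lemma \ref{lem:entries}, for $q\nmid x_1$ the row $q$ of $M$ takes on this vector the value
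\begin{equation}\label{eq:twochars}
\aleg{x_0x_1}{q}\quad\text{if }q\in B_i,\qquad\qquad\aleg{d^\nu x_0x_1}{q}\quad\text{if }q\in B_j .
\end{equation}
If the vector is non-zero, then at least one of $x_0x_1$ and $d^\nu x_0x_1$ is not a square.

\begin{lemma}\label{lem:low}
In Model I we have $\PP(\dim\ker M^0>m)\ll2^{-m/2}$.
\end{lemma}

\begin{proof}
Let $\lambda=2^{m/2}$. We show that the expected number of vectors in $\ker M^0$ with $x_1\leq y^\lambda$ is $O(\lambda)$. The lemma then follows from \eqref{eq:b0} and Markov's inequality.

Fix $x_0,x_1,\nu$. For $q\in S$, the map $x_1\mapsto(x_1,D_0)_q$ is a non-principal character whose conductor is a power of $q$. So, for given $x_0$ and $\nu$, the rows in $S$ confine $x_1$ to $2^{-|S|}\varphi(L)$ classes modulo $L$. In total there are at most $4\varphi(L)$ admissible triples $(x_0,\nu,x_1\bmod L)$.

Each prime $q\mid x_1$ must lie in $B_i\cup B_j$, and the row $q$ then prescribes $\delta_q$. This has probability $2\pi_q\leq1/q$. Each other low prime must avoid $B_i$ if the first symbol in \eqref{eq:twochars} is non-zero, and must avoid $B_j$ if the second is non-zero. We ignore the row $*$. The probability that our vector lies in $\ker M^0$ is therefore
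\begin{equation}\label{eq:prob}
\ll\frac{\Pi}{x_1}\big(\mathcal E(x_0x_1)\,\mathcal E(d^\nu x_0x_1)\big)^{1/2},\qquad\text{where }\ \Pi=\exp\Big(-\sum_{p\leq y,\ p\nmid L}\frac1p\Big)\ll\frac{L}{\varphi(L)\log y}.
\end{equation}

Choose $X_0$, in terms of $L$, such that Lemma \ref{lem:euler} applies for $X\geq X_0$ to all the values $c=x_0$ and $c=d^\nu x_0$. We split $X_0<x_1\leq y^\lambda$ into $O(\lambda\log y)$ dyadic ranges and use the inequality of arithmetic and geometric means. These $x_1$ contribute
\[
\ll\Pi\cdot\frac{\varphi(L)}{L}\cdot\lambda\log y\ll\lambda .
\]
For a non-zero vector with $x_1\leq X_0$, one of the two factors $\mathcal E$ in \eqref{eq:prob} is $O_L(1)$ by Lemma \ref{lem:onesided}, and the other is at most $1/\Pi$. These vectors contribute $O_L(\Pi^{1/2})=o(1)$. The zero vector contributes $1$.
\end{proof}

\subsection{The high primes}

\begin{lemma}\label{lem:high}
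In Model I, with probability $1-O(2^{-m/2})$, the matrix $M_{ij}$ satisfies conditions \textup{(A)}, \textup{(B)} and \textup{(C)} of Lemma \ref{lem:LA} with $I_1=H_i$ and $I_2=H_j$.
\end{lemma}

\begin{proof}
Condition (A) is Lemma \ref{lem:low}. Each of $|H_i|$ and $|H_j|$ is a sum of independent Bernoulli variables and has mean $2g+o(1)$. By Chernoff's bound, the probability that (C) fails is exponentially small in $g=m^3$.

For (B), put $y_1=y^{\exp g}$. By \eqref{eq:b0} we have $Lb_0\leq y_1$ with probability $1-O(e^{-g})$. Fix a low configuration with this property and with (A). We must show that each non-zero vector of $\ker M^0$ is detected by a high row, and that each non-zero vector of $\ker(M^0)^T$ is detected by a high column. There are at most $2^{m+1}$ such vectors.

We claim that for each of them there are an index $i'\in\{i,j\}$ and a real non-principal character $\chi$ modulo $Lb_0$ such that every $p\in H_{i'}$ with $\chi(p)=-1$ detects it. For $\ker M^0$ this follows from \eqref{eq:twochars}. A vector of $\ker(M^0)^T$ is a set of rows. On the column $p\in H_i$, the row $*$ vanishes, and each other row $q$ of $M^0$ gives a non-principal character of $p$ whose conductor is a power of $q$. This proves the claim unless the set of rows is $\{*\}$. In that case the column $p\in H_j$ gives $\aleg{-d}{p}$, which is non-principal because $d\neq-1$.

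By Lemma \ref{lem:onesided} and Mertens' theorem,
\[
\sum_{\substack{y_1<p\leq z\\\chi(p)=-1}}\frac1p\geq\frac g2-O(1).
\]
So the probability that $H_{i'}$ contains no such prime is $\ll e^{-g/2}$. Summing over the vectors gives $O(2^me^{-g/2})=O(2^{-m})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
(i) Put $Q=L/a_i$. The values $\ell_i(t)$ are the integers in $(1,QN+1]$ that are $1$ modulo $Q$. By the prime number theorem for the fixed modulus $Q$,
\[
\sum_{t\leq N}\alpha_i(t)\geq(1+o(1))\sum_{\substack{b\leq z\\\gcd(b,Q)=1}}\frac{QN}{\varphi(Q)\,b\log N}-z^2=(\varepsilon+o(1))N .
\]

(ii) Choose $\mathcal V$ containing $i$ and $j$. By Lemma \ref{lem:modelII} we may work in Model II. Conditions (A), (B) and (C) depend neither on $\sigma$ nor on the symbols $\delta_p$ of the high primes. By Lemma \ref{lem:high} they hold with probability $1-O(2^{-m/2})$.

Condition on everything except $\sigma$ and these $\delta_p$. Then $M_{ij}$ is a fixed matrix plus a uniformly random symmetric matrix on $H_i\cup H_j$. If (A), (B) and (C) hold, Lemma \ref{lem:LA} shows that $G_{ij}>0$ with probability $1-O(2^{-m})$. In that case
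\[
G_{ij}\geq2^{-|H_i||H_j|}\geq\theta .
\]
Since $2^{-m/2}=\varepsilon^3$, this proves (ii).

(iii) Take $\mathcal V=\{i_1,i_2,i_3,i_4\}$ and work in Model II. Fix everything except the entries of $\sigma$ that join $H_{i_1}$ to $H_{i_2}$. The last three factors do not depend on these entries. The first factor has mean zero over them, by the definition of $G_{i_1i_2}$. So the expectation in Model II is zero, and Lemma \ref{lem:modelII} gives (iii).
\end{proof}

\section{Proof of Theorem \ref{thm1}, Theorem \ref{thm2} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm2}]
We insert $F_{ij}=G_{ij}+\Delta_{ij}$ into \eqref{eq:C}. For every $t$ we have
\[
\sum_{i\neq j}\alpha_i\alpha_jG_{ij}\geq\theta\Big(\Big(\sum_i\alpha_i\Big)^2-k-\#\{(i,j):i\neq j,\ G_{ij}<\theta\}\Big).
\]
By Cauchy--Schwarz and Proposition \ref{prop} (i), (ii), the average of the right-hand side is at least
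\[
\theta k^2\big(\varepsilon^2-k^{-1}-O(\varepsilon^3)\big).
\]

The real symmetric matrix $\Delta=(\Delta_{ij})$ has operator norm at most $(\tr\Delta^4)^{1/4}$. Hence
\[
\Big|\sum_{i,j}\alpha_i\alpha_j\Delta_{ij}\Big|\leq k\,(\tr\Delta^4)^{1/4}.
\]
The right-hand side no longer involves the $\alpha_i$. In $\tr\Delta^4$ there are $O(k^3)$ terms with a repeated index, and Proposition \ref{prop} (iii) applies to the others. By H\"older's inequality we obtain
\[
\frac{\mathcal C(N)}{k^2}\geq\theta\big(\varepsilon^2-O(\varepsilon^3)\big)-O\big(e^{-1/(40\varepsilon)}+k^{-1/4}\big).
\]
By \eqref{eq:par} we have $\theta\varepsilon^2=2^{-16m^6-m/3}$, whereas $e^{-1/(40\varepsilon)}=\exp(-2^{m/6}/40)$. We may therefore fix first $m$ and then $k$ so large that $k^{-1}\leq\theta\varepsilon^2/12$ and
\[
\mathcal C(N)\geq\tfrac12\theta\varepsilon^2k^2\qquad\text{for all large }N .
\]

So for each large $N$ there is a pair $i<j$ with $\alpha_i=\alpha_j=F_{ij}=1$ for at least $\theta\varepsilon^2N/2$ values $t\leq N$. All prime factors of $\ell_i\ell_j$ exceed $k$. Hence at most $3N/k$ values of $t$ have $p^2\mid\ell_i\ell_j$ for some $p\leq z$. For the remaining values, Lemma \ref{lem:corank} shows that $n=n_{ij}(t)$ satisfies
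\[
\rk_4\Cl^+\big(\QQ(\sqrt{dn(n+1)})\big)=r .
\]
This gives at least $\theta\varepsilon^2N/4$ distinct integers $n\leq2LN$, and proves the statement for the narrow class group.

The $n$ that are not exactly divisible by any prime $q\equiv3\bmod4$ with $q\nmid d$ have density zero, since the sum of $1/q$ over these primes diverges. For all other $n$ the two $4$-ranks agree, by Lemma \ref{lem:redei}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor}]
A quadratic unit in $(1,X]$ is determined by its norm $\pm1$ and its trace, which lies in $[1,X+1]$. So there are at most $2X+2$ such units, and $\#\mathcal F(X)\leq2X+2$.

For $n\leq(X-2)/4$, the number $2n+1+2\sqrt{n(n+1)}$ is a unit of $\QQ(\sqrt{n(n+1)})$ in $(1,X]$. If it is not fundamental, it is a power of a quadratic unit in $(1,\sqrt X]$. This happens for $O(\sqrt X\log X)$ values of $n$. The other $n$ give distinct members of $\mathcal F(X)$. Theorem \ref{thm1} now follows from Theorem \ref{thm2} with $d=1$. Corollary \ref{cor} is the case $r=0$.
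\end{proof}

\section{The expected density}\label{sec:density}

We end with what the argument leaves open. It uses only integers $n$ in a few progressions for which both $n$ and $n+1$ have a very large prime factor. For general $n$ the R\'edei matrix contains Legendre symbols between large prime factors of $n$ and large prime factors of $n+1$, and we have no control over these. This is why we obtain a lower bound and not an asymptotic formula. The fields $\QQ(\sqrt{t^2+4})$, whose fundamental unit has norm $-1$, are not reached at all. The value $d=-1$ is excluded because the row $*$ then vanishes, so that the $4$-rank is positive for every $n$ that we construct.

The shape of $M_{ij}$ suggests what the densities should be. The numbers \eqref{eq:gerth} are the limiting probabilities that a large random matrix over $\FF_2$, with $w$ more columns than rows, has corank $r$. For $d>1$ our matrix has one more column than it has rows, as one expects of a real field. For $d=1$ the known unit forces the extra norm $n+1$, and the matrix is square. We therefore expect the real fields $\QQ(\sqrt{n(n+1)})$ to follow \eqref{eq:gerth} with $w=0$, which is the law for imaginary fields. We have not proved this.

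\end{document}
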